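\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Sht}{{\rm Sht}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Tautological classes on Newton strata]{Tautological Classes on the Supersingular Locus\\ and on Newton Strata}
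\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every codimension, the tautological classes on the moduli space of principally polarized abelian varieties in characteristic $p$ that are represented by cycles on the supersingular locus. We also find all relations between the Chern classes of the Hodge bundle in the cohomology of this locus. In both respects the supersingular locus behaves like a Schubert variety in the Lagrangian Grassmannian. We prove the analogous results for all Newton strata, also on projective Shimura varieties of Hodge type, whether split at $p$ or not.
\end{abstract}

\maketitle

\section{Introduction}
The Newton polygon of an abelian variety in characteristic $p>0$ records the slopes of Frobenius on its Dieudonn\'e module, and the abelian variety is supersingular when every slope is $1/2$. The Newton polygon stratifies the moduli space $\A_g$ of principally polarized abelian varieties over $k=\overline{\FF}_p$. The smallest stratum is the supersingular locus $S_g$, which is complete and of pure dimension $\lfloor g^2/4\rfloor$ by \cite{L-O}.

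On a smooth toroidal compactification $\tilde{\A}_g$ the Chern classes $\lambda_i$ of the Hodge bundle $\EE$ generate the tautological subring $R_g$ of the rational Chow ring. This ring is isomorphic to the Chow ring of the Lagrangian Grassmannian, and the classes of the Ekedahl-Oort strata were computed in it in \cite{vdG,E-vdG}. Wedhorn and Ziegler \cite{W-Z} extended this to Shimura varieties of Hodge type, and announced that the classes of Newton strata are tautological too. The main theorem of van der Geer and Harashita \cite[Thm.\ 1.1]{vdG-H} states that $[S_g]$ is a multiple of $\lambda_g\lambda_{g-2}\lambda_{g-4}\cdots$. It concerns one cycle on $S_g$, the fundamental cycle.

In this paper we treat the cycles of all dimensions on $S_g$, and on every other Newton stratum. The answer is given in terms of the Schubert basis of $R_g$, which is indexed by the strict partitions $\xi=(\xi_1>\cdots>\xi_r>0)$ with $\xi_1\leq g$. Put
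$$
Q_{i,j}=\lambda_i\lambda_j+2\sum_{n=1}^{j}(-1)^n\lambda_{i+n}\lambda_{j-n}\qquad (i>j\geq 0),
$$
and let $Q_\xi$ be the Pfaffian of the $Q_{\xi_a,\xi_b}$ with $a<b$, where a part $0$ is added if $r$ is odd. We write $\xi\supseteq\xi'$ if $\xi_a\geq \xi'_a$ for all $a$, and we set $\delta_g=(g,g-2,g-4,\ldots)$. We fix a prime $\ell\neq p$.

\begin{theorem}\label{MainThm}
For all $g$ and $p$ the following holds.
\begin{enumerate}
\item[(i)] A class in $R_g$ is represented by a cycle with rational coefficients on $S_g$ if and only if it is a linear combination of the $Q_\xi$ with $\xi\supseteq\delta_g$.
\item[(ii)] The kernel of $R_g\to H^*(S_g,\QQ_\ell)$ is spanned by the $Q_\xi$ with $\xi\not\subseteq\delta_{g-1}$. The image is the rational cohomology ring of the Schubert variety with class $Q_{\delta_g}$ and has dimension $\binom{g}{\lfloor g/2\rfloor}$.
\end{enumerate}
\end{theorem}

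In the lowest codimension one finds that $[S_g]$ is a multiple of $Q_{\delta_g}$. For $g\leq 4$ this is the monomial of \cite{vdG-H}. For $g\geq 5$ it is not; for instance $Q_{\delta_5}=\lambda_5\lambda_3\lambda_1-2\lambda_5\lambda_4$. So the statement in \cite{vdG-H} has to be corrected for $g\geq5$, see Remark \ref{monomial}.

Theorem \ref{MainThm} is a case of a proportionality principle for Newton strata. Let $S$ be either $\tilde{\A}_g$ or the special fibre over $k$ of a projective integral canonical model of a Shimura variety of Hodge type with hyperspecial level at $p$. Attached to $S$ are an adjoint group $G$ over $\ZZ_p$, a minuscule coweight $\mu$, a flag variety $\F$, and an isomorphism $\tau$ of $\CH^*(\F)$ onto the tautological ring of $S$. The Schubert varieties $\Omega_\chi\subset\F$ are indexed by the Weyl conjugates $\chi$ of $\mu$. Let $S_{\leq b}$ be the closed Newton stratum with Newton point $\nu_b$. We put
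$$
\Omega_{\leq b}=\bigcup_{\bar\chi\leq\nu_b}\Omega_\chi ,
$$
where $\bar\chi$ is the average of the Galois conjugates of $\chi$. If $G$ is not split, this union is in general reducible.

\begin{theorem}\label{2ndThm}
Let $\alpha\in\CH^*(\F)$, and let $S_{\leq b}$ be any closed Newton stratum.
\begin{enumerate}
\item[(i)] The class $\tau(\alpha)$ vanishes on $S\setminus S_{\leq b}$ if and only if $\alpha$ vanishes on $\F\setminus\Omega_{\leq b}$. This holds in the rational Chow ring as well as in $\ell$-adic cohomology.
\item[(ii)] The class $\tau(\alpha)$ vanishes in $H^*(S_{\leq b},\QQ_\ell)$ if and only if $\alpha$ vanishes in $H^*(\Omega_{\leq b},\QQ_\ell)$.
\end{enumerate}
\end{theorem}

The cycles come from a local result, Theorem \ref{localThm}. It gives the Chow ring of the complement of every closed Newton stratum in the stack of local $G$-shtukas of type $\mu$, for all unramified adjoint groups, including $E_6$ and $E_7$, and for all $p$. To prove it we degenerate a Newton stratum to a locus defined by valuations of principal minors. This bounds the classes that it can carry, and a second degeneration shows that one of its components has non-zero class. We then produce all the other classes from this one with isogeny correspondences and the Chevalley formula.

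Several ingredients are due to others. The correspondences are those that Xiao and Zhu \cite{X-Z} obtain from the geometric Satake equivalence, following V.~Lafforgue \cite{Laf}; we compute their action on tautological classes. The Schubert classes of lowest codimension in $\Omega_{\leq b}$ span the weight space that occurs in the conjecture of Chen and Zhu, proved in \cite{Z-Z,Nie}. The cycles and operators of Section \ref{tight} are modelled on those of Mirkovi\'c-Vilonen \cite{M-V} and Braverman-Gaitsgory \cite{B-G}. To control arbitrary cycles on $S_{\leq b}$ we use the Hodge-Tate period map \cite{Sch,C-S}, with the familiar fact that small Schubert varieties for a rational Borel subgroup consist of unstable points.

We do not compute the factor in $[S_g]\in\QQ\, Q_{\delta_g}$ or its dependence on $p$, and we do not treat the compactifications of Shimura varieties other than $\A_g$.

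\tableofcontents

\section{The stack of local shtukas and its Chow ring}\label{setup}
Let $W=W(k)$, with valuation $\ord$ and Frobenius $\sigma$. Let $G$ be an adjoint semisimple group scheme over $\ZZ_p$, with a maximal torus $T$ and opposite Borel subgroups $B=TU$ and $B^-=TU^-$ over $\ZZ_p$. The simple roots $\alpha_i$ and fundamental weights $\omega_i$ $(i\in I)$ of $G_W$ are permuted by $\sigma$. For $\beta=\sum\beta_i\alpha_i^\vee$ we put $|\beta|=\sum\beta_i$, and we write $\beta\geq0$ if all $\beta_i\geq 0$.

Let $\mu$ be a dominant minuscule coweight and $\Lambda$ its Weyl orbit. We discard the $\QQ_p$-simple factors of $G$ on which $\mu$ is trivial, as they play no role. Let $K=L^+G$ be the perfect group scheme with $K(k)=G(W)$; it contains $T_k$ by the Teichm\"uller lift. We put
$$
X=Kp^\mu K,\qquad \F=X/K,\qquad \Sht=[X/K]_\sigma ,
$$
where the last quotient is by $\sigma$-conjugation $x\mapsto h^{-1}x\sigma(h)$. The $T$-fixed points of the flag variety $\F$ are the $p^\chi K$ with $\chi\in\Lambda$. The closure $\Omega_\chi$ of the $B$-orbit of $p^\chi K$ has codimension $|\mu-\chi|$, and it contains $p^{\chi'}K$ exactly when $\chi'\leq\chi$.

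All cycles and Chow groups have rational coefficients. Closed subsets of $X$, and of similar spaces, are understood to be pulled back from the quotient by a congruence subgroup of $K$. These quotients are perfections of smooth varieties and the transition maps are affine space bundles, so codimensions and Chow groups do not depend on the level. Cycles are taken on a smooth model, different models being compared by flat pullback. The fundamental cycle of an irreducible set then depends on the model only through a power of $p$. We use the following fact, see \cite[Sections 2.3 and 6.7]{Brion}.

\smallskip
\noindent (A) {\sl Pullback of Chow groups along a torsor under a connected linear group is surjective. Its kernel is generated by the action of the characteristic classes of positive degree.}
\smallskip

\begin{lemma}\label{chow}
Let $T$ act on $X$ by ordinary conjugation. The pullback maps
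$$
\CH_T^*(\F)\to\CH_T^*(X),\qquad \CH^*(\F)\to\CH^*(X),\qquad \CH^*(\Sht)\to\CH^*(X)
$$
are isomorphisms. The last one remains so over every open substack of $\Sht$.
\end{lemma}
\begin{proof}
The second map is surjective by (A), and hence so is the first by Nakayama's lemma. The first is injective, because $\CH_T^*(\F)$ is detected on the fixed points, and these lift to the fixed points $p^\chi\in X$. Reducing modulo $\CH^{>0}(BT)$ we see that the second is bijective.

The stabilizer of $p^\mu$ in $K\times K$ has the diagonal $T$ as a maximal torus. So the two maps $\CH^*(BG)\to\CH^*_{K\times K}(X)$ coincide. On $\Sht$ they differ by $\sigma^*$, and $1-\sigma^*$ is invertible on $\CH^n(BG)$ for $n>0$, since the eigenvalues of $\sigma^*$ have absolute value $p^n$. Thus the characteristic classes of $X\to\Sht$ vanish, and we apply (A).
\end{proof}

We identify the three non-equivariant rings. They have the $[\Omega_\chi]$ as a basis.

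Let $B(G,\mu)$ be the partially ordered set of $\sigma$-conjugacy classes that meet $X$. For $b\in B(G,\mu)$, with dominant Newton point $\nu_b$, the set $X_{\leq b}$ of elements with Newton point $\leq\nu_b$ is closed, see \cite{Katz,R-R}. For a $\sigma$-orbit $O\subset I$ put $\omega_O=\sum_{i\in O}\omega_i$ and
$$
m_O(b)=\lceil\langle\omega_O,\mu-\nu_b\rangle\rceil,\qquad c(b)=\sum_O m_O(b).
$$
The set $\Lambda_{\leq b}=\{\chi\in\Lambda:\bar\chi\leq\nu_b\}$ is given by the inequalities $\langle\omega_O,\mu-\chi\rangle\geq m_O(b)$. We need a standard consequence of purity.

\smallskip
\noindent (B) {\sl Every irreducible component of $X_{\leq b}$ has codimension at most $c(b)$.}
\smallskip

Indeed, if $b$ is not maximal, Chai's length formula \cite[Thm.\ 7.4]{Chai} provides $b'>b$ with $c(b')=c(b)-1$. By strong purity for isocrystals with $G$-structure \cite{Ham}, each component of $X_{\leq b}$ has codimension at most $1$ in a component of $X_{\leq b'}$. See \cite[Section 5]{Vie} for this argument.

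We denote by $I_b\subset\CH^*(X)$ the ideal of classes of cycles supported on $X_{\leq b}$.

\section{A degeneration of the Newton strata}\label{degeneration}
For a dominant character $\omega$ of $T$, let $M_\omega$ be a $G_W$-stable lattice in the irreducible representation with lowest weight $-\omega$. We take it over $\ZZ_p$ if $\sigma\omega=\omega$. Let $e$ be the projection onto the lowest weight line, and define the principal minor $\Delta_\omega$ by $exe=\Delta_\omega(x)e$. Thus $\Delta_\omega(utu^-)=\omega(t)^{-1}$ for $u\in U$, $t\in T$ and $u^-\in U^-$.

Choose $N>0$ such that all $N\omega_i$ are characters. For $\eta\in\{0,\mu\}$ and $x\in Kp^\eta K$ we put
$$
d(x)=\sum_i d_i(x)\,\alpha_i^\vee,\qquad d_i(x)=\langle\omega_i,\eta\rangle+\tfrac1N\ord\Delta_{N\omega_i}(x).
$$
If $x=utu^-$ over $W[1/p]$ with $t\in p^\kappa T(W)$, then $d(x)=\eta-\kappa$. Such $x$ are $p$-adically dense and $p^{\langle\omega,\eta\rangle}x$ preserves $M_\omega$, so $d_i$ takes values in $\ZZ_{\geq0}\cup\{\infty\}$. The sets $\{d\geq\beta\}$ are closed, and stable under $B(W)$ on the left and $B^-(W)$ on the right.

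On a product $E$ of copies of $K$ and $X$ we let $d$ be the sum of these functions over the factors. For an irreducible closed $C\subset E$ we write $d(C)$ for the generic value of $d$ on $C$, which is finite.

\begin{lemma}\label{codim}
We have $\codim C\geq|d(C)|$.
\end{lemma}
\begin{proof}
It suffices to show that $\{d=\beta\}$ has codimension at least $|\beta|$ in $K$ and in $X$. If $G$ splits over $\FF_q$, the Gindikin-Karpelevich formula \cite{Lan} for the Haar probability measure reads
$$
\int_{G(W(\FF_q))}y^{d(h)}\,dh=c_q\prod_{\alpha>0}\frac{1-q^{-1-|\alpha^\vee|}y^{\alpha^\vee}}{1-q^{-|\alpha^\vee|}y^{\alpha^\vee}},
$$
where $c_q\leq1$ is the volume of $\{d=0\}$. So $\{d=\beta\}$ has volume $O(q^{-|\beta|})$, and the Lang-Weil estimate gives the claim for $K$. In $X$, an element over the Schubert cell of $\chi$ is $x=up^\chi h$ with $u\in U(W)$ and $h\in K$, and $d(x)=\mu-\chi+d(h)$. As the cell has codimension $|\mu-\chi|$, the claim for $X$ follows fibre by fibre.
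\end{proof}

Let $\rho^\vee$ be the sum of the fundamental coweights, and put $t_z=\rho^\vee([z])\in K$ for $z\in\GG_m$. Let $E$ be a product of $r$ factors, one equal to $X$ and the others to $K$. We consider the flat map
$$
\pi:E\times\GG_m^r\to X,\qquad (x,z)\mapsto t_{z_1}x_1t_{z_2}x_2\cdots t_{z_r}x_r .
$$

\begin{lemma}\label{limit}
Let $x\in E$, and take closures in $E\times\mathbb A^r$.
\begin{enumerate}
\item[(i)] If $(x,0)$ is in the closure of $\pi^{-1}\{d\geq\beta\}$, then $d(x)\geq\beta$.
\item[(ii)] If $(x,0)$ is in the closure of $\pi^{-1}(X_{\leq b})$, then $\langle\omega_O,d(x)\rangle\geq m_O(b)$ for all $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $M_\omega$ the operator $[z]^{\langle\omega,\rho^\vee\rangle}t_z$ extends to $z=0$ with value $e$. Therefore the family of endomorphisms
$$
\Phi(x,z)=p^{\langle\omega,\mu\rangle}[z_1\cdots z_r]^{\langle\omega,\rho^\vee\rangle}\pi(x,z)
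$$
of $M_\omega$ extends to $E\times\mathbb A^r$. The image of $\Phi(x,0)=p^{\langle\omega,\mu\rangle}ex_1\cdots ex_r$ lies in the lowest weight line, and its diagonal entry on that line has valuation $\langle\omega,d(x)\rangle$. Taking $\omega=N\omega_i$ gives (i).

For (ii) take $\omega=N\omega_O$. On $\pi^{-1}(X_{\leq b})$ all slopes of $\Phi\sigma$ are at least $s=\langle\omega,\mu-\nu_b\rangle$. By Katz's slope estimate \cite[1.5]{Katz} there is a constant $a$ such that on this set all entries of $(\Phi\sigma)^n$ have valuation at least $ns-a$, for every $n$. These conditions are closed. At $(x,0)$ they give $n\langle\omega,d(x)\rangle\geq ns-a$ for every $n$. So the integer $\langle\omega_O,d(x)\rangle$, if finite, is at least $\langle\omega_O,\mu-\nu_b\rangle$.
\end{proof}

\begin{lemma}\label{fixed}
Let $\Sigma\subset X$ be closed and stable under conjugation by $T$. Let $\Lambda'\subset\Lambda$ be closed under passing to smaller elements, and suppose that it contains every $\chi$ with $p^\chi\in\Sigma$. Then every class in $\CH_T^*(X)$ supported on $\Sigma$ is a $\CH^*(BT)$-linear combination of the $[\Omega_\chi]_T$ with $\chi\in\Lambda'$.
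\end{lemma}
\begin{proof}
By Lemma \ref{chow} we can write the class as $\sum f_\chi[\Omega_\chi]_T$. Suppose that $f_\chi\neq0$ for some $\chi\notin\Lambda'$, and take such a $\chi$ maximal. The restriction to $p^\chi$ is then $f_\chi$ times the product of the normal weights of $\Omega_\chi$. This is non-zero, although $p^\chi\notin\Sigma$.
\end{proof}

The limit for $z\to0$ of a cycle on $E\times\GG_m$ is the intersection of its closure with $E\times\{0\}$. It has the same class as the restriction to $z=1$, also equivariantly. Limits preserve effectivity, commute with flat pullback in $E$, and are unchanged by the substitution $z\mapsto z^p$. For a cycle $Y$ on $X$ we put
$$
Y_0=\lim_{z\to0}\{x: t_zx\in Y\},
$$
where the braces denote flat pullback. Thus $[Y_0]=[Y]$.

\begin{proposition}\label{upper}
The ideal $I_b$ lies in the span of the $[\Omega_\chi]$ with $\chi\in\Lambda_{\leq b}$.
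\end{proposition}
\begin{proof}
If $Y$ is supported on $X_{\leq b}$, then by Lemma \ref{limit} the cycle $Y_0$ is supported on
$$
\Sigma=\{x\in X:\langle\omega_O,d(x)\rangle\geq m_O(b)\text{ for all }O\}.
$$
By (A) its class lifts to a $T$-equivariant class supported on $\Sigma$. Since $d(p^\chi)=\mu-\chi$, Lemma \ref{fixed} applies with $\Lambda'=\Lambda_{\leq b}$.
\end{proof}

\section{Tight cycles}\label{tight}
In this section we show that $I_b$ is non-zero in codimension $c(b)$. As $X$ is not complete, this does not follow from effectivity alone.

\begin{definition}
An irreducible closed subset $C\subset E$ is {\sl tight} if $\codim C=|d(C)|$. A {\sl tight cycle} is a linear combination of tight subsets of the same codimension.
\end{definition}

By Lemma \ref{codim} a tight subset $C$ is an irreducible component of $\{d\geq d(C)\}$, and a tight subset of a product is a product of tight subsets. In particular, tight subsets of $K$ or $X$ are stable under $B(W)\times B^-(W)$. The tight divisors in $K$ are the $D_i=\{d_i\geq1\}$. We normalize these as pullbacks of the reduced Schubert divisors of $G_k$, so that $\sigma^*D_{\sigma i}=pD_i$.

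For a tight cycle $C$ on $X$, the cycles
$$
\delta^l C=\lim_{z\to0}\{(h,x):ht_zx\in C\},\qquad \delta^r C=\lim_{z\to0}\{(x,h):xt_zh\in C\}
$$
on $K\times X$ and $X\times K$ are tight by Lemmas \ref{codim} and \ref{limit}(i). We define $\sL_iC$ and $\sR_iC$ by requiring that $D_i\times\sL_iC$ is the part of $\delta^lC$ with first factor $D_i$, and that $\sR_iC\times D_i$ is the part of $\delta^rC$ with second factor $D_i$. The operators $\sL_i$ and $\sR_i$ act on tight cycles, lower the codimension by one and preserve effectivity.

\begin{lemma}\label{relations}
We have $\sL_i\sR_j=\sR_j\sL_i$. If $Y$ is a component of $X_{\leq b}$ of codimension $c(b)$, then $Y_0$ is tight and
$$
\sL_iY_0=p\,\sR_{\sigma i}Y_0 .
$$
\end{lemma}
\begin{proof}
Suppose that the closure of a cycle of codimension $c$ on $E\times\GG_m^2$ meets $E\times\{0\}$ in a subset of codimension at least $c$ of $E$. Then this intersection is proper, and both iterated limits are equal to the intersection cycle, see \cite[Section 2.4]{Ful}. By Lemmas \ref{codim} and \ref{limit} this applies to the two families below.

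The first family is $\{(h,x,h'):ht_{z_1}xt_{z_2}h'\in C\}$. Its iterated limits are $(1\times\delta^r)\delta^lC$ and $(\delta^l\times1)\delta^rC$. Comparing the parts with outer factors $D_i$ and $D_j$ gives the first assertion.

The cycle $Y_0$ is tight by the same two lemmas. As $K$ is connected, $Y$ is invariant under $\sigma$-conjugation. Conjugating by $t_{z_1}h$ gives two descriptions of our second family:
$$
\{(h,x):t_{z_1}h\,t_{z_2}x\in Y\}=\{(h,x):t_{z_2}x\,t_{z_1^p}\sigma(h)\in Y\}.
$$
If we let $z_1\to0$ first, the left side gives $\delta^lY_0$. If we let $z_2\to0$ first, the right side gives the pullback of $\delta^rY_0$ under $(h,x)\mapsto(x,\sigma(h))$. Now use $\sigma^*D_{\sigma i}=pD_i$.
\end{proof}

\begin{lemma}\label{class}
If $C$ is a tight cycle on $X$ with $[C]=0$, then $[\sL_iC]=[\sR_iC]$ for all $i$.
\end{lemma}
\begin{proof}
By Lemma \ref{fixed} the class $[C]_T$ for the conjugation action involves only Schubert varieties of codimension at least $\codim C$. For reasons of degree its coefficients are constants. Hence $[C]=0$ implies $[C]_T=0$.

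Let $T\times T$ act on $K$ and $X$ by $x\mapsto txt'^{-1}$. The divisor $D_i$ is cut out by a semi-invariant function that is invariant under the diagonal. So its class is $\theta_i-\theta_i'$, where $(\theta_i)$ and $(\theta'_i)$ are the same basis of $\CH^1(BT)$, taken in the two factors. By (A) we can lift a homogeneous basis $(a_j)$ of $\CH^*(X)$ to classes $\tilde a_j\in\CH^*_{K\times K}(X)$. By Nakayama's lemma
$$
[C]_{T\times T}=\sum_j f_j(\theta,\theta')\,\tilde a_j
$$
with polynomials $f_j$. The $\tilde a_j$ form a basis of the free module $\CH^*_T(X)$, so $f_j(\theta,\theta)=0$.

Now let $T$ act on $K\times X$ by left multiplication on $K$. The equivariant class of $\delta^lC$ is the pullback of $[C]_{T\times1}$ under multiplication, that is,
$$
\sum_j f_j(\theta,0)\otimes a_j\in\CH^*(B\backslash G)\otimes\CH^*(X).
$$
Here the classes $[D_i]=\theta_i$ form a basis of $\CH^1(B\backslash G)$. Arguing in the same way on the right, we find
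$$
[\sL_iC]=\sum_j\frac{\partial f_j}{\partial\theta_i}(0,0)\,a_j,\qquad [\sR_iC]=-\sum_j\frac{\partial f_j}{\partial\theta'_i}(0,0)\,a_j .
$$
These agree because $f_j(\theta,\theta)=0$.
\end{proof}

\begin{lemma}\label{nonzero}
If $C\subsetneq X$ is a tight subset, then $\sL_iC\neq0$ or $\sR_iC\neq0$ for some $i$.
\end{lemma}
\begin{proof}
The set $C$ is not stable under $K\times K$. By symmetry we may assume that it is not stable under $K$ on the right. As it is stable under $B^-(W)$, there is an $i$ such that $C$ is not stable under the image of the root homomorphism $\varphi:{\rm SL}_2(W)\to G(W)$ of $\alpha_i$.

Put $\beta=d(C)$. Let $x\in C$ be a point with $d(x)=\beta$ that lies on no other component of $\{d\geq\beta\}$. Write $x=utu^-$, and let $a\in W[1/p]$ be the coordinate of $u^-$ at the root $-\alpha_i$. Then
$$
d(x\varphi(h))=\beta+\ord(ah_{12}+h_{22})\,\alpha_i^\vee .
$$
If $a\in W$, the irreducible set $x\varphi({\rm SL}_2(W))$ lies in $\{d\geq\beta\}$, hence in $C$. This cannot hold for all such $x$, so we may assume $\ord a=-\epsilon<0$.

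Choose $h_0\in{\rm SL}_2(W)$ with $(a,1)h_0=(0,p^{-\epsilon})$, and put $x_0=x\varphi(h_0)$. Then
$$
d(x_0\varphi(h))=\beta+(\ord h_{22}-\epsilon)\,\alpha_i^\vee .
$$
The set of $h$ with $\ord h_{22}\geq\epsilon$ is irreducible and contains $h_0^{-1}$, so $x_0\varphi(h)\in C$ for all these $h$. Since $Ct_z=C$, it follows that $x_0\varphi(h)\,t_z\,\varphi(h')\in C$ whenever $z\neq0$ and
$$
h_{22}h'_{22}+[z]\,h_{21}h'_{12}\equiv0\pmod{p^\epsilon}.
$$
This congruence consists of $\epsilon$ equations in $(h,h',z)$. For $z=0$ it defines a set of codimension $\epsilon$ in the space of pairs $(h,h')$. So no component of the solution set is contained in $z=0$.

Now take $\ord h_{22}=\epsilon-1$ and $\ord h'_{22}=1$. The pair $(x_0\varphi(h),\varphi(h'))$ then lies on a component $C'\times C''$ of $\delta^rC$. We have $d(C')\leq\beta-\alpha_i^\vee$ and $d(C'')\leq\alpha_i^\vee$, and equality holds because $C'\times C''$ is tight of codimension $|\beta|$. Thus $C''=D_i$ and $\sR_iC\neq0$.
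\end{proof}

\begin{proposition}\label{nonvanishing}
Some component of $X_{\leq b}$ has codimension $c(b)$ and non-zero class.
\end{proposition}
\begin{proof}
Let $w$ be a product of simple reflections, one from each $\sigma$-orbit, with a lift $\dot w\in G(W)$. The twisted Coxeter element $w\sigma$ fixes no non-zero coweight. So the elements $t_z\dot wp^\mu$ have Newton point $0$, and they all lie on one component $Y$ of $X_{\leq b}$. The support of $Y_0$ contains $\dot wp^\mu$, so $Y_0\neq0$. By Lemmas \ref{codim} and \ref{limit} we have $\codim Y\geq c(b)$, with equality by (B).

Suppose that $[Y]=0$. We show by induction on $n$ that all classes
$$
\gamma(i_1,\ldots,i_n)=[\sL_{i_1}\cdots\sL_{i_n}Y_0]
$$
vanish. If they do for $n-1$, then Lemmas \ref{class} and \ref{relations} give
$$
\gamma(i_1,\ldots,i_n)=[\sR_{i_1}\sL_{i_2}\cdots\sL_{i_n}Y_0]=p^{-1}\gamma(i_2,\ldots,i_n,\sigma^{-1}i_1).
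$$
After finitely many such steps we return to the original sequence, so $\gamma(i_1,\ldots,i_n)=0$.

By Lemma \ref{relations}, any product of operators $\sL_i$ and $\sR_j$ applied to $Y_0$ is a multiple of a product of operators $\sL_i$ applied to $Y_0$, and so has class zero. But by Lemma \ref{nonzero} one such product is a non-zero effective cycle of codimension $0$. This is a contradiction.
\end{proof}

\section{Isogeny correspondences}\label{correspondences}
By a {\sl block} of $\CH^*(X)$ we mean the span of all $[\Omega_\chi]$ with a given average $\bar\chi$. If $G$ is split, each block is spanned by a single Schubert class. We will show that $I_b$ is a sum of blocks.

For a sequence $\eta=(\eta_1,\ldots,\eta_r)$ of dominant minuscule coweights put
$$
X_\eta=\prod_j Kp^{\eta_j}K,\qquad \Gr_\eta=Kp^{\eta_1}K\times^K\cdots\times^KKp^{\eta_r}K/K .
$$
The iterated flag bundle $\Gr_\eta$ maps to the affine Grassmannian $\Gr=LG/K$ by multiplication. By Lemma \ref{chow} for $G^r$ we have $\CH^*(X_\eta)=\bigotimes_j\CH^*(X_{\eta_j})$. The pullback $\CH^*(\Gr_\eta)\to\CH^*(X_\eta)$ is surjective by (A), hence bijective by a count of dimensions. We put
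$$
V_\eta=\CH^*(X_\eta)\otimes\overline{\QQ}_\ell=H^*(\Gr_\eta,\overline{\QQ}_\ell).
$$

Let $\hat G$ be the dual group, which is simply connected. We use the geometric Satake equivalence of Zhu \cite[Section 2]{Zhu} in the following form; see also \cite[Section 3]{X-Z}.
\begin{enumerate}
\item[(S1)] The space $V_{\eta_j}$ is the minuscule representation of $\hat G$ with highest weight $\eta_j$. For a maximal torus $\hat T$ and a suitable identification $X^*(\hat T)=X_*(T)$, the class $[\Omega_\chi]$ has weight $\chi$.
\item[(S2)] The $\hat G$-linear maps between tensor products $V_\eta$ and $V_{\eta'}$ are spanned by the correspondences given by the components of $\Gr_\eta\times_{\Gr}\Gr_{\eta'}$ of dimension $(\dim\Gr_\eta+\dim\Gr_{\eta'})/2$.
\end{enumerate}
The tensor structure in \cite{Zhu} is defined by multiplying equivariant classes pulled back from the stacks $K\backslash\Gr_{\eta_j}$. On $X_\eta$ this becomes the exterior product used above.

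Frobenius is an isomorphism of perfect $k$-schemes $X_\eta\to X_{\sigma\eta}$. The maps $\sigma^*:V_{\sigma\eta}\to V_\eta$ respect tensor products and the spaces of correspondences in (S2). By our assumption on $\mu$, the sum of the minuscule representations of $\hat G$ is faithful, so every irreducible representation occurs in some $V_\eta$. Tannaka duality therefore gives an automorphism $\phi$ of $\hat G$ with
$$
\sigma^*(yv)=\phi(y)\,\sigma^*(v)\qquad(y\in\hat G).
$$

\begin{lemma}\label{phi}
The automorphism $\phi$ is semisimple, its fixed group $\hat G^\phi$ lies in $\hat T$, and the eigenspaces of $\hat G^\phi$ on $V_\mu$ are the blocks.
\end{lemma}
\begin{proof}
In $V_{\eta_j}$ we have $\sigma^*[\Omega_{\sigma\chi}]=p^{|\eta_j-\chi|}[\Omega_\chi]$. If $\sigma^n$ acts trivially on $I$, then $\phi^n$ is therefore conjugation by an element of $\hat T$ on which every simple root takes the value $p^{-n}$. Its centralizer is $\hat T$, which proves the first two statements.

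For $t\in\hat T$ the element $\phi(t)$ acts on $[\Omega_\chi]$ by $(\sigma\chi)(t)$. So the character group of $\hat G^\phi$ is $X_*(T)/(1-\sigma)X_*(T)$. It is torsion free, since $\sigma$ permutes the fundamental coweights. Hence two weights agree on $\hat G^\phi$ exactly when their averages agree.
\end{proof}

\begin{proposition}\label{blocks}
The ideal $I_b$ is a sum of blocks.
\end{proposition}
\begin{proof}
Let $I(\eta)\subset V_\eta$ be the span of the classes supported where the $\sigma$-conjugacy class of $x_1\cdots x_r$ is $\leq b$. Two kinds of maps respect these subspaces.

The first kind are the $\hat G$-linear maps. By (A), a class in $I(\eta)$ comes from a class on $\Gr_\eta\times_{\Gr}LG$ supported over the Newton strata $\leq b$ of $LG$. After base change to $LG$, the correspondences in (S2) are proper correspondences over $LG$. So they preserve this condition.

The second kind come from the rotation $X_\eta\times X_{\eta'}\to X_{\eta'}\times X_{\sigma\eta}$ given by $(x,x')\mapsto(x',\sigma(x))$. It does not change the $\sigma$-conjugacy class of the product. So its pullback
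$$
r:V_{\eta'}\otimes V_{\sigma\eta}\to V_\eta\otimes V_{\eta'},\qquad v'\otimes v\mapsto\sigma^*v\otimes v',
$$
maps $I(\eta',\sigma\eta)$ to $I(\eta,\eta')$.

Write $V=V_\mu$. The dual $V_\eta^*$ is again a tensor product of minuscule representations. Thus $I(\mu)=I_b\otimes\overline{\QQ}_\ell$ is stable under all composites
$$
V\xrightarrow{\ f\ }V_\eta^*\otimes V\otimes V_{\sigma\eta}\xrightarrow{\ r\ }V_\eta\otimes V_\eta^*\otimes V\xrightarrow{{\rm ev}\otimes1}V \eqno(1)
$$
in which $f$ is $\hat G$-linear. We determine the span of these operators.

Let $\hat G$ act on its coordinate ring $\mathcal O(\hat G)$ through the twisted conjugation $u\mapsto y^{-1}u\phi(y)$. The maps
$$
V_\eta^*\otimes V_{\sigma\eta}\to\mathcal O(\hat G),\qquad v^*\otimes v\mapsto\bigl(u\mapsto\langle v^*,u\,\sigma^*v\rangle\bigr),
$$
are equivariant, and together they are surjective by the Peter-Weyl theorem. They turn $f$ into an element $\psi_f$ of $(\mathcal O(\hat G)\otimes{\rm End}\,V)^{\hat G}$, and the operator (1) is $\psi_f(1)$. Since $\hat G$ is reductive, the $\psi_f$ span this space.

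The twisted conjugacy class of $1$ is $\hat G^\phi\backslash\hat G$, and it is closed because $\phi$ is semisimple \cite[Thm.\ 9.2]{Borel}. So restriction of functions to this class is surjective. Taking invariants, we see that evaluation at $1$ maps $(\mathcal O(\hat G)\otimes{\rm End}\,V)^{\hat G}$ onto ${\rm End}_{\hat G^\phi}(V)$. By Lemma \ref{phi} this algebra is the product of the full endomorphism algebras of the blocks. A subspace stable under it is a sum of blocks.
\end{proof}

\section{The classes supported on a Newton stratum}
We can now prove the local result.

\begin{theorem}\label{localThm}
For every $b\in B(G,\mu)$ the $[\Omega_\chi]$ with $\bar\chi\leq\nu_b$ form a basis of $I_b$. Consequently
$$
\CH^*(\Sht\setminus\Sht_{\leq b})\cong\CH^*(\F\setminus\Omega_{\leq b}).
$$
\end{theorem}
\begin{proof}
By Propositions \ref{upper} and \ref{blocks}, the ideal $I_b$ is spanned by the $[\Omega_\chi]$ with $\chi$ in a subset $\Lambda'\subset\Lambda_{\leq b}$, and membership of $\Lambda'$ depends only on $\bar\chi$. By Proposition \ref{nonvanishing} there is a $\chi\in\Lambda'$ with $|\mu-\chi|=c(b)$. It satisfies $\langle\omega_O,\mu-\chi\rangle=m_O(b)$ for all $O$, and hence $\bar\chi'\leq\bar\chi$ for all $\chi'\in\Lambda_{\leq b}$.

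So it suffices to prove that $\chi\in\Lambda'$, $\chi'\in\Lambda$ and $\bar\chi'\leq\bar\chi$ imply $\chi'\in\Lambda'$. As $I_b$ is an ideal, Chevalley's formula for multiplication by an ample class shows that
$$
\chi\in\Lambda',\ \langle\alpha_j,\chi\rangle=1\quad\Longrightarrow\quad\chi-\alpha_j^\vee\in\Lambda'. \eqno(2)
$$
We use induction on $|\chi-\chi'|$. If this number is $0$, then $\bar\chi'=\bar\chi$ and we are done.

Otherwise $\beta=\bar\chi-\bar\chi'$ is non-zero and $\geq0$. By positive definiteness there is an $i$ with $\beta_i>0$ and $\langle\alpha_i,\beta\rangle>0$. For the orbit $O$ of $i$ we then have $\langle\omega_O,\chi-\chi'\rangle\geq1$, and $\langle\alpha_j,\chi-\chi'\rangle>0$ for some $j\in O$. Thus $\langle\alpha_j,\chi\rangle=1$ or $\langle\alpha_j,\chi'\rangle=-1$. In the first case we use (2) and then the induction hypothesis for the pair $(\chi-\alpha_j^\vee,\chi')$. In the second case the induction hypothesis gives $\chi'+\alpha_j^\vee\in\Lambda'$, and then we use (2).

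The last assertion follows from Lemma \ref{chow} and the localization sequence.
\end{proof}

\section{The tautological ring of a Newton stratum}\label{global}
Let $S$ be as in Theorem \ref{2ndThm}. For $\tilde{\A}_g$ we may add a level structure prime to $p$ and refine the cone decomposition, since pullback and pushforward compare the statements before and after. So $S$ is the special fibre of a smooth projective scheme $\mathcal S$ over $W$.

The Dieudonn\'e crystal of the universal abelian scheme with its tensors, evaluated on Witt vectors, defines a morphism
$$
f:S^{\rm perf}\to\Sht,
$$
see \cite[Section 7]{X-Z}; this fixes the normalization of $\mu$. On $\tilde{\A}_g$ we use the extension to a logarithmic Dieudonn\'e crystal \cite[Section 1.3]{MP}, evaluated with the Teichm\"uller lift of the logarithmic structure. The Newton polygon at a boundary point is then that of the abelian part times an ordinary abelian variety. We have $S_{\leq b}=f^{-1}(\Sht_{\leq b})$, and we put
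$$
\tau=f^*:\CH^*(\F)=\CH^*(\Sht)\to\CH^*(S).
$$
Up to a Frobenius twist, $\tau$ sends Chern classes of homogeneous bundles to those of automorphic bundles. Its image is thus the tautological ring, cf.\ \cite{W-Z}. In the top codimension $\dim S=\dim\F$ we have
$$
\deg\tau(\alpha)=v\deg\alpha \eqno(3)
$$
with a constant $v$. This constant is non-zero, by \cite{vdG} for $\tilde{\A}_g$ and by ampleness of the Hodge line bundle in the other case.

\begin{proposition}\label{HT}
The image of the tautological ring in $H^*(S_{\leq b},\QQ_\ell)$ has dimension at most $\#\Lambda_{\leq b}$.
\end{proposition}
\begin{proof}
Let $\mathcal S_\infty$ be the generic fibre over $\CC_p$ with infinite level at $p$, and let $\pi_{\rm HT}:\mathcal S_\infty\to\F\ell$ be the Hodge-Tate period map. It pulls the homogeneous bundles attached to representations of the Levi subgroup back to the corresponding automorphic bundles. See \cite[Thm.\ 2.1.3]{C-S}, and \cite{Sch,P-S} for $\tilde{\A}_g$.

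We recall its relation with Newton points. Let $s$ be a geometric point of rank one of $\mathcal S_\infty$. Modifying the trivial $G$-bundle on the Fargues-Fontaine curve by $\pi_{\rm HT}(s)$ gives the bundle attached to the isocrystal of the reduction of $s$, see \cite{C-S,DHKZ}. If $s$ reduces to the boundary of $\tilde{\A}_g$, one applies this to the $p$-divisible group of the abelian part times an ordinary one, which has the same Hodge-Tate filtration.

The Borel subgroup $B$ is defined over $\QQ_p$, so it induces a $B$-reduction of the modified bundle. The $B$-orbits in $\F\ell$ are indexed by $\Lambda$ in such a way that over the orbit $C_\chi$ this reduction has slope $\bar\chi$, see \cite[Section 2]{CFS}. Here $C_\mu$ is a point, and the closure of $C_\chi$ consists of the $C_{\chi'}$ with $\chi'\geq\chi$. The slope of a reduction is bounded by the Harder-Narasimhan polygon. Therefore, if $s$ reduces into $S_{\leq b}$, then $\pi_{\rm HT}(s)$ lies in the Zariski open set
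$$
\mathcal U=\bigcup_{\chi\in\Lambda_{\leq b}}C_\chi .
$$

Let $\mathcal T$ be the tube of $S_{\leq b}$ in the generic fibre, and $\mathcal T_\infty$ its preimage in $\mathcal S_\infty$. We have shown that $\pi_{\rm HT}$ maps $\mathcal T_\infty$ to $\mathcal U$. Consider an integral polynomial in Chern classes of homogeneous bundles that vanishes in the integral Chow ring of $\mathcal U$. The corresponding tautological class vanishes in $H^*(\mathcal T_\infty,\ZZ/\ell^n)$ for all $n$. The group of the tower $\mathcal T_\infty\to\mathcal T$ has a pro-$p$ subgroup of finite index $m$. By averaging, $m$ times the class vanishes in $H^*(\mathcal T,\ZZ/\ell^n)$. As $\mathcal S$ is smooth, this group is $H^*(S_{\leq b},\ZZ/\ell^n)$ by \cite[Section 3]{Ber}.

Hence the image in question is a quotient of $\CH^*(\mathcal U)$, which has dimension $\#\Lambda_{\leq b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2ndThm}]
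By Theorem \ref{localThm}, the ideal $I_b$ consists of the classes that vanish on $\F\setminus\Omega_{\leq b}$, and these classes vanish on $\Sht\setminus\Sht_{\leq b}$. So for $\alpha\in I_b$ the class $\tau(\alpha)$ is represented by a cycle on $S_{\leq b}$.

Let $J_b$ be the kernel of $\CH^*(\F)\to H^*(S_{\leq b},\QQ_\ell)$. By what we just saw and by (3), it is orthogonal to $I_b$ for the Poincar\'e pairing of $\F$. By Proposition \ref{HT} its codimension is at most $\dim I_b$. Hence $J_b=I_b^\perp$. Since the homology of $\Omega_{\leq b}$ has its Schubert varieties as a basis, $I_b^\perp$ is the kernel of restriction to $\Omega_{\leq b}$. This proves (ii).

Finally suppose that $\tau(\alpha)$ vanishes in the cohomology of $S\setminus S_{\leq b}$. Then it lifts to cohomology with support in $S_{\leq b}$, so its product with $\tau(J_b)$ is zero in cohomology. By (3) we get $\alpha\in J_b^\perp=I_b$. This proves (i).
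\end{proof}

\section{The supersingular locus}
For $S=\tilde{\A}_g$ the group is ${\rm PGSp}_{2g}$ and $\F$ is the Lagrangian Grassmannian. The set $\Lambda$ consists of the vectors $\chi=(\pm\frac12,\ldots,\pm\frac12)$. To $\chi$ we attach the strict partition $\xi$ whose parts are the numbers $g+1-j$ with $\chi_j<0$.

By Pragacz's formula \cite[Section 6]{Pra}, the class $[\Omega_\chi]$ is the polynomial $Q_\xi$ in the Chern classes of the dual of the tautological subbundle. On $S$ this subbundle corresponds to the image of Frobenius in de Rham cohomology, whose dual is $\EE^{(p)}$. Thus $\tau[\Omega_\chi]=p^{|\xi|}Q_\xi$.

The number $\langle\omega_i,\mu-\chi\rangle$ counts the parts of $\xi$ that exceed $g-i$, while $\langle\omega_i,\mu-\nu_b\rangle$ is the sum of the $i$ smallest slopes. So Theorem \ref{2ndThm} takes the following form.

\begin{corollary}\label{Siegel}
Let $s_1\leq\cdots\leq s_{2g}$ be the slopes of a symmetric Newton polygon. The classes in $R_g$ represented by cycles on its closed stratum in $\tilde{\A}_g$ are spanned by the $Q_\xi$ with
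$$
\#\{a:\xi_a>g-i\}\geq s_1+\cdots+s_i\qquad(i=1,\ldots,g).
$$
\end{corollary}

\begin{proof}[Proof of Theorem \ref{MainThm}]
When all slopes are $1/2$, the condition of Corollary \ref{Siegel} says that $\xi_a\geq g+2-2a$ for all $a$, that is, $\xi\supseteq\delta_g$. This gives (i).

The Poincar\'e dual of $Q_\xi$ is indexed by the complement of $\xi$ in $\{1,\ldots,g\}$. Taking complements reverses the order and sends $\delta_g$ to $\delta_{g-1}$. So the kernel and the image in (ii) are given by Theorem \ref{2ndThm}(ii). Finally, $\Lambda_{\leq b}$ is the set of sequences of $g$ signs with non-positive partial sums, and there are $\binom{g}{\lfloor g/2\rfloor}$ of these.
\end{proof}

\begin{corollary}
The class $[S_g]$ is a non-zero multiple of $Q_{\delta_g}$.
\end{corollary}
\begin{proof}
Let $b$ be the supersingular class. By Theorem \ref{localThm}, the class $Q_{\delta_g}$ is the pullback of a class with support in $\Sht_{\leq b}$. As $S_g$ has pure codimension $|\delta_g|$, the pullback with supports is a well-defined combination of the components of $S_g$. Hecke correspondences prime to $p$ are \'etale and preserve $f$. They also connect any two components, since the components correspond to the classes in a single genus \cite[4.9]{L-O}. So all components occur with the same coefficient, which is non-zero because $Q_{\delta_g}\neq0$.
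\end{proof}

\begin{remark}\label{monomial}
For $g\geq5$ we have in $R_g$
$$
\lambda_g\lambda_{g-2}\lambda_{g-4}=Q_{(g,g-2,g-4)}+2\,\lambda_g\lambda_{g-1}\lambda_{g-5}.
$$
Multiply by $\lambda_{g-6}\lambda_{g-8}\cdots$. Products of Schubert classes have non-negative coefficients in the Schubert basis. The last term gives a square-free monomial, hence a non-zero class, and it involves only partitions with $\xi_2=g-1$. So $\lambda_g\lambda_{g-2}\lambda_{g-4}\cdots$ is not a multiple of $Q_{\delta_g}$, and by Theorem \ref{MainThm} it is not represented by any cycle on $S_g$. For example, $Q_{(3,2,1)}$ has degree zero on $S_5$, whereas its product with $\lambda_5\lambda_3\lambda_1$ has non-zero degree. Thus for $g\geq5$ the monomial in \cite[Thm.\ 1.1]{vdG-H} must be replaced by $Q_{\delta_g}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ber} V.\ Berkovich: {\sl Vanishing cycles for formal schemes II.} Invent.\ Math.\ \textbf{125} (1996), 367--390.

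\bibitem{Borel} A.\ Borel: {\sl Linear algebraic groups.} Second edition. Springer Verlag, 1991.

\bibitem{B-G} A.\ Braverman, D.\ Gaitsgory: {\sl Crystals via the affine Grassmannian.} Duke Math.\ J.\ \textbf{107} (2001), 561--575.

\bibitem{Brion} M.\ Brion: {\sl Equivariant Chow groups for torus actions.} Transform.\ Groups \textbf{2} (1997), 225--267.

\bibitem{C-S} A.\ Caraiani, P.\ Scholze: {\sl On the generic part of the cohomology of compact unitary Shimura varieties.} Ann.\ of Math.\ \textbf{186} (2017), 649--766.

\bibitem{Chai} C.-L.\ Chai: {\sl Newton polygons as lattice points.} Amer.\ J.\ Math.\ \textbf{122} (2000), 967--990.

\bibitem{CFS} M.\ Chen, L.\ Fargues, X.\ Shen: {\sl On the structure of some $p$-adic period domains.} Camb.\ J.\ Math.\ \textbf{9} (2021), 213--267.

\bibitem{DHKZ} P.\ Daniels, P.\ van Hoften, D.\ Kim, M.\ Zhang: {\sl Igusa stacks and the cohomology of Shimura varieties.} arXiv:2408.01348.

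\bibitem{E-vdG} T.\ Ekedahl, G.\ van der Geer: {\sl Cycle classes of the E-O stratification on the moduli of abelian varieties.} In: Algebra, Arithmetic, and Geometry, Vol.\ I, 567--636. Birkh\"auser, 2009.

\bibitem{Ful} W.\ Fulton: {\sl Intersection theory.} Second edition. Springer Verlag, 1998.

\bibitem{vdG} G.\ van der Geer: {\sl Cycles on the moduli space of abelian varieties.} In: Moduli of Curves and Abelian Varieties, 65--89. Vieweg, 1999.

\bibitem{vdG-H} G.\ van der Geer, S.\ Harashita: {\sl The cycle class of the supersingular locus of principally polarized abelian varieties.} arXiv:2307.14393.

\bibitem{Ham} P.\ Hamacher: {\sl The almost product structure of Newton strata in the deformation space of a Barsotti-Tate group with crystalline Tate tensors.} Math.\ Z.\ \textbf{287} (2017), 1255--1277.

\bibitem{Katz} N.\ Katz: {\sl Slope filtration of $F$-crystals.} Ast\'erisque \textbf{63} (1979), 113--163.

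\bibitem{Laf} V.\ Lafforgue: {\sl Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale.} J.\ Amer.\ Math.\ Soc.\ \textbf{31} (2018), 719--891.

\bibitem{Lan} R.\ Langlands: {\sl Euler products.} Yale University Press, 1971.

\bibitem{L-O} K.-Z.\ Li, F.\ Oort: {\sl Moduli of supersingular abelian varieties.} Lecture Notes in Mathematics \textbf{1680}. Springer Verlag, 1998.

\bibitem{MP} K.\ Madapusi Pera: {\sl Toroidal compactifications of integral models of Shimura varieties of Hodge type.} Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ \textbf{52} (2019), 393--514.

\bibitem{M-V} I.\ Mirkovi\'c, K.\ Vilonen: {\sl Geometric Langlands duality and representations of algebraic groups over commutative rings.} Ann.\ of Math.\ \textbf{166} (2007), 95--143.

\bibitem{Nie} S.\ Nie: {\sl Irreducible components of affine Deligne-Lusztig varieties.} Camb.\ J.\ Math.\ \textbf{10} (2022), 433--510.

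\bibitem{P-S} V.\ Pilloni, B.\ Stroh: {\sl Cohomologie coh\'erente et repr\'esentations galoisiennes.} Ann.\ Math.\ Qu\'ebec \textbf{40} (2016), 167--202.

\bibitem{Pra} P.\ Pragacz: {\sl Algebro-geometric applications of Schur $S$- and $Q$-polynomials.} In: Topics in Invariant Theory, Lecture Notes in Mathematics \textbf{1478}, 130--191. Springer Verlag, 1991.

\bibitem{R-R} M.\ Rapoport, M.\ Richartz: {\sl On the classification and specialization of $F$-isocrystals with additional structure.} Compositio Math.\ \textbf{103} (1996), 153--181.

\bibitem{Sch} P.\ Scholze: {\sl On torsion in the cohomology of locally symmetric varieties.} Ann.\ of Math.\ \textbf{182} (2015), 945--1066.

\bibitem{Vie} E.\ Viehmann: {\sl On the geometry of the Newton stratification.} arXiv:1511.03156.

\bibitem{W-Z} T.\ Wedhorn, P.\ Ziegler: {\sl Tautological rings of Shimura varieties and cycle classes of Ekedahl-Oort strata.} arXiv:1811.04843.

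\bibitem{X-Z} L.\ Xiao, X.\ Zhu: {\sl Cycles on Shimura varieties via geometric Satake.} arXiv:1707.05700.

\bibitem{Z-Z} R.\ Zhou, Y.\ Zhu: {\sl Twisted orbital integrals and irreducible components of affine Deligne-Lusztig varieties.} Camb.\ J.\ Math.\ \textbf{8} (2020), 149--241.

\bibitem{Zhu} X.\ Zhu: {\sl Affine Grassmannians and the geometric Satake in mixed characteristic.} Ann.\ of Math.\ \textbf{185} (2017), 403--492.

\end{thebibliography}
\end{document}
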